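\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{pb}[thm]{Problem}
\newenvironment{rk}{\begin{remark}\rm}{\end{remark}}

\newcommand{\real}{{\mathbb R}}
\newcommand{\ent}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ty}{\mathsf t}

\begin{document}

\title[The optimal K-convexity theorem]{The optimal K-convexity theorem and vector-valued Littlewood-Paley-Stein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal form of Pisier's theorem that Banach spaces of nontrivial type are K-convex. The K-convexity constant of a space $X$ with type $p$ constant $\ty_p(X)$ satisfies $K(X)\le(16\,\ty_p(X))^{p'/2}$, and every Banach space $X$ contains an almost isometric copy of $\ell_1^n$ with $n$ proportional to $K(X)^2$. Both exponents are sharp; the estimates previously available for $p<2$ were exponential. The proof is elementary. It also applies to operators: a product of operators of types $p_1,\dots,p_m$ is K-convex as soon as $\sum_j1/p_j'>1/2$, and this threshold is sharp. As applications, we identify the analyticity constant of symmetric convolution semigroups on $L_r(X)$ up to an absolute factor, and we determine the optimal dependence on the martingale cotype constant in their Littlewood-Paley-Stein inequality. The latter result answers a question of Xu on the heat semigroup.
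\end{abstract}

\maketitle

\section{Introduction}

Let $D_n=\{-1,1\}^n$ carry the uniform probability and let $X$ be a nonzero Banach space, real or complex. A function $f:D_n\to X$ has a Walsh expansion $f=\sum_A\widehat f(A)w_A$, where $w_A(x)=\prod_{l\in A}x_l$. The \emph{Rademacher projection} $R$ keeps the terms with $|A|=1$. For $1<r<\infty$ put
$$K_r(X)=\sup_{n\ge1}\big\|R: L_r(D_n;X)\to L_r(D_n;X)\big\|,\qquad K(X)=K_2(X).$$
The space $X$ is \emph{K-convex} if $K(X)<\infty$ (see \cite{MP}). For $1<p\le2$, the \emph{type $p$ constant} $\ty_p(X)$ is the least $C$ such that
$$\Big(\E\Big\|\sum_i\e_ix_i\Big\|^2\Big)^{1/2}\le C\Big(\sum_i\|x_i\|^p\Big)^{1/p}$$
for all finite sequences in $X$, where the $\e_i$ are independent uniform signs. We write $p'$ for the conjugate index of $p$.

The following is the main result of \cite{P2}.

\begin{thm}[Pisier]\label{pisier}
A Banach space $X$ is K-convex iff it is of type $p$ for some $p>1$, iff it does not contain the spaces $\ell_1^n$ uniformly. In this case every symmetric convolution semigroup on a locally compact abelian group $G$ is analytic on $L_r(G;X)$ for $1<r<\infty$.
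\end{thm}

This theorem is the basis of the duality between type and cotype, and it is a main tool in the construction of super-expanders \cite{MN} and in the theory of vector-valued polynomials on the cube \cite{EI}. Its companion for uniformly convex spaces supplies the analyticity on which Xu's solution \cite{X1} of the vector-valued Littlewood-Paley-Stein problem of \cite{MTX} rests.

Theorem~\ref{pisier} leaves a basic question unanswered: how large can $K(X)$ be in terms of $\ty_p(X)$? In geometric terms, how large a copy of $\ell_1^n$ is forced by a large K-convexity constant? For $p=2$ the bound $K(X)\le C\,\ty_2(X)$ is classical (see \cite{TJ}). For $p<2$, Pisier's proof first obtains the analyticity of a semigroup in a thin sector from a theorem of Beurling and Kato, and then recovers $R$ by a contour integral. As far as we know, the bounds given by this proof and its variants \cite{MS,Ma,HNVW} are all at least exponential in $\ty_p(X)^{p'}$, and no polynomial bound was known. Our main result settles the question.

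\begin{thm}\label{main}
Let $X$ be a Banach space.
\begin{enumerate}[\rm(i)]
\item For every $1<p\le2$,
$$K(X)\le\big(16\,\ty_p(X)\big)^{p'/2}.$$
\item For every $0<\e<1$ there is $c_\e>0$, depending only on $\e$, with the following property. If $1\le n\le c_\e K(X)^2$, then $X$ contains unit vectors $e_1,\dots,e_n$ such that
$$\Big\|\sum_{i=1}^na_ie_i\Big\|\ge(1-\e)\sum_{i=1}^n|a_i|,\quad\forall\,a_1,\dots,a_n\in\real.$$
\item The exponents $p'/2$ in {\rm(i)} and $2$ in {\rm(ii)} are optimal.
\end{enumerate}
\end{thm}

\begin{rk}
Since $K(X)=K(X^*)$, part (ii) gives copies of $\ell_1^n$ of the same dimension in $X^*$. Part (i) makes the usual consequences of K-convexity polynomial in the type constant. For instance, if $X$ has cotype $q$ with constant $C_q$, then $\ty_{q'}(X^*)\le(16\,\ty_p(X))^{p'/2}C_q$. The same factor can replace $K(X)$ in the estimates of Figiel and Tomczak-Jaegermann \cite{FT} on complemented Euclidean subspaces.
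\end{rk}

The proof of (i) uses no complex analysis. It compares two estimates for the odd part of the noise operator on $D_n$. An upper bound follows from the type of $X$ by taking a majority vote. A lower bound holds at correlation of order $1/\|R\|$, because the higher order terms are controlled by powers of $\|R\|$ itself.

The method also explains why Theorem~\ref{pisier} holds for spaces although it fails for operators. For a bounded operator $u:X\to Y$ define $\ty_p(u)$ by putting $ux_i$ on the left hand side of the type inequality. Define $K(u)$ as the supremum over $n$ of the norms of $R\ot u:L_2(D_n;X)\to L_2(D_n;Y)$.

\begin{thm}\label{operators}
Let $1<p_1,\dots,p_m\le2$ and $\sigma=\sum_j1/p_j'$.
\begin{enumerate}[\rm(i)]
\item If $\sigma>1/2$, then for all operators $u_j:X_{j-1}\to X_j$ between Banach spaces
$$K(u_m\cdots u_1)\le C\prod_{j=1}^m\ty_{p_j}(u_j),$$
where $C$ depends only on $m$ and $\sigma$.
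\item If $\sigma<1/2$, there are operators $u_j$ with $\ty_{p_j}(u_j)\le1$ and $K(u_m\cdots u_1)=\infty$.
\end{enumerate}
\end{thm}

We now turn to semigroups. A \emph{symmetric diffusion semigroup} on a $\sigma$-finite measure space $\Omega$ is a semigroup $\{T_t\}_{t>0}$ of positive unital operators which are contractive on all $L_r(\Omega)$, and which is selfadjoint and strongly continuous on $L_2(\Omega)$ (see \cite{St}). We use the same letter for a scalar operator and for its tensor product with ${\rm Id}_X$, and we write $\partial T_t$ for the derivative of the semigroup at time $t$. Bounded analyticity amounts to $\sup_t\|t\,\partial T_t\|<\infty$.

A \emph{symmetric convolution semigroup} is a symmetric diffusion semigroup of the form $T_tf=\mu_t*f$, where the $\mu_t$ are symmetric probability measures on a second countable locally compact abelian group $G$. The model example is the heat semigroup $H_t=e^{t\Delta}$ of $\real^d$. The next theorem shows that the two halves of Theorem~\ref{pisier} are governed by the same constant.

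\begin{thm}\label{analytic}
Let $X$ be a Banach space and $1<r<\infty$.
\begin{enumerate}[\rm(i)]
\item Every symmetric convolution semigroup satisfies
$$\sup_{t>0}\big\|t\,\partial T_t\big\|_{L_r(G;X)\to L_r(G;X)}\le K_r(X).$$
\item Conversely, there is an absolute constant $C$ such that
$$K_r(X)\le C\,\sup_{d\ge1}\,\sup_{t>0}\big\|t\,\partial H_t\big\|_{L_r(\real^d;X)\to L_r(\real^d;X)}.$$
\item Let $T=S^2$, where $S$ is the convolution by a symmetric probability measure on $G$. Then for $1<p\le2$
$$\sup_{n\ge1}\,n\big\|T^n-T^{n-1}\big\|_{L_2(G;X)\to L_2(G;X)}\le\big(64\,\ty_p(X)\big)^{p'}.$$
\end{enumerate}
\end{thm}

The finiteness of the supremum in (iii) for K-convex $X$ is due to Lancien and Le Merdy \cite{LL}.

Let $2\le q<\infty$. The \emph{martingale cotype $q$ constant} $M_q(X)$ is the least $M$ such that
$$\sum_n\E\|f_n-f_{n-1}\|^q\le M^q\sup_n\E\|f_n\|^q$$
for all finite $X$-valued $L_q$-martingales. Xu \cite{X1} proved that if $M_q(X)<\infty$, then for every symmetric diffusion semigroup and every $1<r<\infty$
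\begin{equation}\label{LPS}
\left\|\Big(\int_0^\infty\big\|t\,\partial T_tf\big\|_X^q\,\frac{dt}t\Big)^{1/q}\right\|_{L_r(\Omega)}\le L\,\|f\|_{L_r(\Omega;X)},\quad\forall\,f\in L_r(\Omega;X).
\end{equation}
Explicit values of $L$ were later computed by Hyt\"onen and Lappas \cite{HL}. The case of the heat semigroup of $\real^d$ with $r=q$ had been obtained by Hyt\"onen and Naor \cite{HN}, who needed it for the affine approximation of Lipschitz maps. Their constant is linear in $M_q(X)$ but grows with $d$. In \cite[Section~1]{X2}, Xu showed that $L\le C_d\max(r^{1/q},r')M_q(X)$ for the heat semigroup, and asked whether $C_d$ can be taken independent of $d$. We determine the correct dimension free behavior.

\begin{thm}\label{g}
Let $2\le q<\infty$, and let $X$ be a Banach space with $M=M_q(X)<\infty$.
\begin{enumerate}[\rm(i)]
\item Every symmetric diffusion semigroup satisfies \eqref{LPS} with $r=q$ and $L=(32M)^q$.
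\item Every symmetric convolution semigroup satisfies \eqref{LPS} with $r=q$ and $L=(50M)^{q/2}$.
\item The exponent $q/2$ is optimal. More precisely, there are absolute constants $c,C>0$ such that for every $d\ge2$ the space $Y=L_1(D_d)$ has $M_q(Y)\le Cd^{1/q}$, while \eqref{LPS} for $Y$ and the heat semigroup of $\real^d$ requires $L\ge c\sqrt d$, whatever $r$ is.
\end{enumerate}
\end{thm}

\begin{rk}
Thus the answer to Xu's question is negative for every $q>2$ and every $r$, and it is affirmative for $r=q=2$.
\end{rk}

Section~2 contains the two estimates on the cube on which everything is based. Theorem~\ref{main} is proved in section~3, Theorems~\ref{operators} and \ref{analytic} in section~4, and Theorem~\ref{g} in section~5. We end with a few problems. The symbol $\les$ stands for an inequality up to an absolute factor.

\section{Two estimates on the discrete cube}

For a real number $\rho$ define
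$$U_\rho f=\sum_A\rho^{|A|}\widehat f(A)w_A\quad\text{and}\quad V_\rho=\frac{U_\rho-U_{-\rho}}2\,.$$
For $|\rho|\le1$ the operator $U_\rho$ is the convolution by the probability density $\prod_l(1+\rho x_l)$, so it is a contraction on $L_r(D_n;X)$. It is a polynomial in $\rho$, and its derivative at the origin is $U_0'=R$.

Given $u:X\to Y$ and $N\ge1$, let $b_N(u)$ be the least $b$ such that
$$\Big(\E\Big\|\frac1N\sum_{i=1}^N\e_i\,ux_i\Big\|^2\Big)^{1/2}\le b\,\Big(\frac1N\sum_{i=1}^N\|x_i\|^2\Big)^{1/2},\quad\forall\,x_1,\dots,x_N\in X.$$
Write $b_N(X)=b_N({\rm Id}_X)$. By H\"older's inequality,
\begin{equation}\label{bN}
b_N(u)\le\ty_p(u)\,N^{-1/p'}.
\end{equation}
Put $\rho_N=N^{-1}\E|\e_1+\dots+\e_N|$. Khintchine's inequality with its best constant gives
\begin{equation}\label{rhoN}
(2N)^{-1/2}\le\rho_N\le N^{-1/2}.
\end{equation}

Let $N$ be odd, let $y^1,\dots,y^N$ be independent uniform points of $D_n$, and let $x$ be their coordinatewise majority, that is, $x_l={\rm sgn}(y^1_l+\dots+y^N_l)$. Then $x$ is uniform. For fixed $i$, the pairs $(x_l,y^i_l)$, $1\le l\le n$, are independent, and each consists of two uniform signs with correlation $\rho_N$. Therefore
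\begin{equation}\label{maj}
\E\big(f(y^i)\,|\,x\big)=U_{\rho_N}f(x)\quad\text{and}\quad\E\big(f(x)\,|\,y^i\big)=U_{\rho_N}f(y^i).
\end{equation}

\begin{lem}\label{upper}
If $N$ is odd and $|\rho|\le\rho_N$, then
$$\big\|V_\rho\ot u:L_2(D_n;X)\to L_2(D_n;Y)\big\|\le b_N(u).$$
Consequently, this norm is at most $3\,\ty_p(u)|\rho|^{2/p'}$ for all $|\rho|\le1$.
\end{lem}

\begin{proof}
Since $V_\rho=U_{\rho/\rho_N}V_{\rho_N}$, we may take $\rho=\rho_N$. Let $g=V_1f$ be the odd part of $f$. Then $\|g\|_2\le\|f\|_2$ and $V_\rho f=U_\rho g$. By \eqref{maj},
$$(V_\rho\ot u)f(x)=\E\Big(\frac1N\sum_{i=1}^Nu\,g(y^i)\,\Big|\,x\Big).$$
As $g$ is odd, the sequence $(g(y^i))_i$ has the same law as $(\e_i\,g(y^i))_i$. Jensen's inequality and the definition of $b_N(u)$ now give $\|(V_\rho\ot u)f\|_2\le b_N(u)\|g\|_2$.

For the last assertion let $\rho\ne0$. If $\rho^2\le1/2$, let $N$ be the largest odd integer not exceeding $1/(2\rho^2)$. Otherwise let $N=1$, and note that $\rho_1=1$. In both cases $|\rho|\le\rho_N$ and $N\ge1/(6\rho^2)$, so we conclude by \eqref{bN}.
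\end{proof}

The second estimate comes from a random partition of the coordinates, a device familiar from decoupling theory. If $\Phi$ is a multiplier of the form $\Phi w_A=\varphi(|A|)w_A$ and $B\subset\{1,\dots,n\}$, let $\Phi^B$ be the same multiplier acting on the variables in $B$ only:
$$\Phi^Bw_A=\varphi(|A\cap B|)\,w_A.$$
By Fubini's theorem, and since functions on $D_{|B|}$ can be viewed as functions on $D_n$, we have
\begin{equation}\label{fubini}
\|\Phi^B\ot u\|\le\|\Phi\ot u\|,
\end{equation}
both norms being taken from $L_r(D_n;X)$ to $L_r(D_n;Y)$.

Let $\lambda_0,\dots,\lambda_m\ge0$ have sum $1$. Form a random partition $(B_0,\dots,B_m)$ of $\{1,\dots,n\}$ by placing each index in $B_j$ with probability $\lambda_j$, independently. Then for all real $s_0,\dots,s_m$
\begin{equation}\label{partition}
U_{\lambda_0s_0+\dots+\lambda_ms_m}=\E\;U_{s_0}^{B_0}U_{s_1}^{B_1}\cdots U_{s_m}^{B_m}.
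\end{equation}
Indeed, both sides multiply $w_A$ by $(\sum_j\lambda_js_j)^{|A|}$.

We denote by $\nabla_h$ the symmetric difference $\nabla_h\varphi(\rho)=\frac12\big(\varphi(\rho+h)-\varphi(\rho-h)\big)$.

\begin{lem}\label{derivatives}
Fix $n$ and $1<r<\infty$. Take all norms on $L_r(D_n;X)$, and put $\kappa=\|R\|$, so that $1\le\kappa<\infty$.
\begin{enumerate}[\rm(i)]
\item If $\lambda_0=\frac12$ and $\lambda_1=\dots=\lambda_m=\frac1{2m}$, then
$$\nabla_h^mU_\rho=\E\;U_{2\rho}^{B_0}V_{2mh}^{B_1}\cdots V_{2mh}^{B_m}.$$
\item For $|\rho|\le\frac12$ and $m\ge1$, the $m$-th derivative satisfies $\|U_\rho^{(m)}\|\le(2m\kappa)^m$.
\item For $0\le\rho<1$ we have $(1-\rho)\|U_\rho'\|\le\kappa$. Moreover, $\kappa\le\frac32\|U'_{1/2}\|$.
\end{enumerate}
\end{lem}

\begin{proof}
We have
$$\nabla_h^mU_\rho=2^{-m}\sum_{\theta\in D_m}\theta_1\cdots\theta_m\,U_{\rho+h(\theta_1+\dots+\theta_m)}.$$
Applying \eqref{partition} with $s_0=2\rho$ and $s_j=2mh\theta_j$, we get (i). Now divide by $h^m$ and let $h\to0$. This yields
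\begin{equation}\label{der}
U_\rho^{(m)}=(2m)^m\,\E\;U_{2\rho}^{B_0}R^{B_1}\cdots R^{B_m},
\end{equation}
and (ii) follows from \eqref{fubini}.

For (iii) we use two instances of \eqref{partition} with $m=1$, the first with $\lambda_0=\rho$ and the second with $\lambda_0=1/3$:
$$U_{\rho+(1-\rho)s}=\E\,U_s^{B_1}\quad\text{and}\quad U_{(2s-1)/3}=\E\,U_{-1}^{B_0}U_s^{B_1}.$$
Differentiate the first at $s=0$ and the second at $s=1/2$. We obtain
$$(1-\rho)U_\rho'=\E\,R^{B_1}\quad\text{and}\quad\tfrac23R=\E\,U_{-1}^{B_0}(U'_{1/2})^{B_1},$$
and it remains to apply \eqref{fubini}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of Theorem~\ref{main} {\rm(i)}]
Assume $\ty_p(X)<\infty$. Fix $n$ and let $\kappa$ be the norm of $R$ on $L_2(D_n;X)$. By Taylor's formula and Lemma~\ref{derivatives} (ii) with $m=3$,
$$\|V_\rho-\rho R\|\le\frac{\rho^3}6\,(6\kappa)^3=36(\rho\kappa)^3,\quad0\le\rho\le\tfrac12.$$
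Take $\rho=1/(10\kappa)$. Then
$$\|V_\rho\|\ge\frac1{10}-\frac{36}{1000}>\frac1{16}\,.$$
Let $N$ be the smallest odd integer with $N\ge(16\,\ty_p(X))^{p'}$. Then $N\le2(16\,\ty_p(X))^{p'}$, and $b_N(X)\le1/16$ by \eqref{bN}. Lemma~\ref{upper} therefore forces $\rho>\rho_N\ge(2N)^{-1/2}$. In other words,
$$\kappa<\frac{\sqrt{2N}}{10}\le\big(16\,\ty_p(X)\big)^{p'/2}.$$
This bound does not depend on $n$, so (i) is proved.
\end{proof}

For part (ii) we must replace the threshold $1/16$ by any number less than $1$.

\begin{lem}\label{delta}
For every $0<\delta<1$ there is a constant $C_\delta$ such that, for every Banach space $X$ and every odd $N$,
$$b_N(X)\le1-\delta\quad\Longrightarrow\quad K(X)\le C_\delta\sqrt N.$$
\end{lem}

\begin{proof}
Suppose not. By \eqref{rhoN} there are spaces $X_j$, odd integers $N_j$ and dimensions $n_j$ such that $b_{N_j}(X_j)\le1-\delta$ and $\kappa_j\rho_{N_j}\to\infty$, where $\kappa_j$ is the norm of $R$ on $L_2(D_{n_j};X_j)$. In particular $\kappa_j\to\infty$. Choose a unit vector $f_j$ of this space and a real linear functional $g_j$ of norm one with $\la g_j,Rf_j\ra\ge\kappa_j/2$. Put
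$$\psi_j(s)=\la g_j,\,U_{s/\kappa_j}f_j\ra,\quad s\in\real.$$
Then $\psi_j'(0)\ge1/2$. On the interval $|s|\le\kappa_j/2$ we have $|\psi_j|\le1$, and Lemma~\ref{derivatives} (ii) gives $|\psi_j'|\le2$ and $|\psi_j''|\le16$. By the Arzel\`a-Ascoli theorem, a subsequence converges locally uniformly, together with first derivatives, to a function $\psi\in C^1(\real)$ with $|\psi|\le1$ and $\psi'(0)\ge1/2$.

Fix $h>0$ and $m\ge1$. For large $j$ we have $2mh/\kappa_j\le\rho_{N_j}$. Lemma~\ref{derivatives} (i), \eqref{fubini} and Lemma~\ref{upper} then give $|\nabla_h^m\psi_j(s)|\le(1-\delta)^m$ for $|s|\le\kappa_j/2$. Hence
\begin{equation}\label{psi}
\|\nabla_h^m\psi\|_\infty\le(1-\delta)^m,\quad\forall\,h>0,\ m\ge1.
\end{equation}

We claim that $\psi$ is constant, which is a contradiction. Let $\omega_0\ne0$ and $h=\pi/(2|\omega_0|)$. Choose an open interval $I$ containing $\omega_0$ on which $|\sin h\omega|>1-\delta/2$. Let $\chi$ be a Schwartz function with $\widehat\chi\in C_c^\infty(I)$, and define $\nu_m$ by $\widehat\nu_m(\omega)=\widehat\chi(\omega)({\rm i}\sin h\omega)^{-m}$. Then $\chi=\nabla_h^m\nu_m$. Estimating $\widehat\nu_m$ and its second derivative, we find
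$$\|\nu_m\|_1\le C\,m^2(1-\delta/2)^{-m}$$
with $C$ independent of $m$. By \eqref{psi}, $\chi*\psi=\nu_m*\nabla_h^m\psi$ tends to $0$ as $m\to\infty$, so $\chi*\psi=0$. Thus the distribution $\widehat\psi$ vanishes near $\omega_0$. It is therefore supported by $\{0\}$. So $\psi$ is a bounded polynomial, and the claim follows.
\end{proof}

It remains to pass from an average over signs to an embedding of $\ell_1^n$. The argument below is Elton's \cite{E}. It uses the Sauer-Shelah lemma: if a set of sign vectors of length at most $N$ has more than $\sum_{j\le k}\binom Nj$ elements, then there is a set of more than $k$ coordinates on which it realizes all choices of signs.

\begin{proof}[Proof of Theorem~\ref{main} {\rm(ii)}]
Put $\delta=(\e/800)^2$ and $c_\e=1/(15\,C_\delta^2)$. Given $1\le n\le c_\e K(X)^2$, choose an odd $N$ with $13n\le N\le14n$. Then $C_\delta\sqrt N<K(X)$, so $b_N(X)>1-\delta$ by Lemma~\ref{delta}. Thus there are $x_1,\dots,x_N\in X$ with
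$$\sum_i\|x_i\|^2=N\quad\text{and}\quad\E\Big\|\sum_i\e_ix_i\Big\|^2>(1-2\delta)N^2.$$
Since $\|\sum_i\e_ix_i\|\le\sum_i\|x_i\|\le N$, it follows that
$$\sum_i\|x_i\|\ge\E\Big\|\sum_i\e_ix_i\Big\|>(1-2\delta)N.$$
Hence $\sum_i(\|x_i\|-1)^2<4\delta N$. Write $x_i=\|x_i\|e_i$ with $\|e_i\|=1$. Then $\sum_i\|x_i-e_i\|\le2\sqrt\delta N$, and so
$$\E\Big\|\sum_i\e_ie_i\Big\|\ge(1-4\sqrt\delta)N.$$

For $\theta\in D_N$ let $x_\theta^*$ be a real linear functional of norm one which norms $\sum_i\theta_ie_i$, and put
$$E_\theta=\{i:\theta_i\,x_\theta^*(e_i)<1-\e\}.$$
Then $\e|E_\theta|\le N-\|\sum_i\theta_ie_i\|$, so the mean of $|E_\theta|$ is at most $N/200$. Hence $|E_\theta|\le N/100$ for at least $2^{N-1}$ values of $\theta$.

By the entropy bound for binomial sums, at most $2^{0.09N}$ subsets of $\{1,\dots,N\}$ have cardinality at most $N/100$. One of them, say $E$, is therefore equal to $E_\theta$ for at least $2^{0.91N-1}$ values of $\theta$. These $\theta$ have at least $2^{0.9N-1}$ distinct restrictions to the complement of $E$. As $N\ge13$,
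$$2^{0.9N-1}>2^{0.82N}\ge\sum_{j\le N/4}\binom Nj.$$
So there is a set $I$ disjoint from $E$, with $|I|>N/4>n$, on which these $\theta$ realize all choices of signs. Given real numbers $(a_i)_{i\in I}$, choose such a $\theta$ with $\theta_ia_i=|a_i|$ for all $i\in I$. Then
$$\Big\|\sum_{i\in I}a_ie_i\Big\|\ge\sum_{i\in I}|a_i|\,\theta_i\,x_\theta^*(e_i)\ge(1-\e)\sum_{i\in I}|a_i|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} {\rm(iii)}]
Let $d\ge2$ and let $Z_d$ be the complex space $L_\infty(D_d)$. Consider the function
\begin{equation}\label{riesz}
f_0:D_d\to L_1(D_d),\qquad f_0(x)(y)=\prod_{l=1}^d(1+x_ly_l).
\end{equation}
For every $x$ we have $\|f_0(x)\|_1=1$ and $\|Rf_0(x)\|_1=d\rho_d\ge\sqrt{d/2}$. By duality, $K(Z_d)\ge\sqrt{d/2}$.

On the other hand, $Z_d$ is $2$-isomorphic to $L_d(D_d)$, so $\ty_2(Z_d)\le2\sqrt d$ by Khintchine's inequality. Interpolating with the triangle inequality, which is the case $p=1$, we get
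\begin{equation}\label{example}
\ty_p(Z_d)\le(4d)^{1/p'}\quad\text{and}\quad K(Z_d)\ge\sqrt{d/2}\,.
\end{equation}
Thus $K(Z_d)\to\infty$ and $K(Z_d)\ge\frac13\,\ty_p(Z_d)^{p'/2}$, so the exponent in (i) cannot be decreased. If $e_1,\dots,e_n\in Z_d$ satisfy the conclusion of (ii), then $(1-\e)n\le\ty_2(Z_d)\sqrt n$. Hence $n\le8(1-\e)^{-2}K(Z_d)^2$, so the exponent in (ii) cannot be increased.
\end{proof}

\section{Proofs of Theorem~\ref{operators} and Theorem~\ref{analytic}}

For an operator $u$, the higher derivatives of $U_\rho\ot u$ are no longer controlled by the first one. We use instead Marchaud's inequality \cite[Chapter~2, Theorem~8.1]{DL}. For a continuous function $\varphi$ on $J=[-\frac12,\frac12]$ let
$$\omega_m(\varphi,s)=\sup\Big\{\Big|\sum_{j=0}^m(-1)^j\binom mj\varphi(a+jh)\Big|:\ 0<h\le s,\ [a,a+mh]\subset J\Big\}.$$
Marchaud's inequality says that for $m\ge2$ and small $t>0$
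\begin{equation}\label{marchaud}
\omega_1(\varphi,t)\le C_m\,t\,\Big(\sup_J|\varphi|+\int_t^1\omega_m(\varphi,s)\,\frac{ds}{s^2}\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{operators}]
(i) The condition $\sigma>1/2$ implies $m\ge2$. Put $u=u_m\cdots u_1$ and $\tau=\prod_j\ty_{p_j}(u_j)$. Let $f$ be a unit vector of $L_2(D_n;X_0)$ and $g$ a real linear functional of norm one on $L_2(D_n;X_m)$. The polynomial $\varphi(\rho)=\la g,(U_\rho\ot u)f\ra$ is bounded by $\|u\|\le\tau$ on $J$. By Lemma~\ref{derivatives} (i),
$$(\nabla_h^mU_\rho)\ot u=\E\;U_{2\rho}^{B_0}\,\big(V_{2mh}^{B_m}\ot u_m\big)\cdots\big(V_{2mh}^{B_1}\ot u_1\big).$$
So \eqref{fubini} and Lemma~\ref{upper} give
$$|\nabla_h^m\varphi(\rho)|\le3^m(2mh)^{2\sigma}\tau,\quad\rho\in J,\ 0<2mh\le1.$$
The difference in the definition of $\omega_m$ equals $\pm2^m\nabla_{h/2}^m\varphi(a+mh/2)$, and there $mh\le1$. Therefore $\omega_m(\varphi,s)\le6^m(ms)^{2\sigma}\tau$. Since $2\sigma>1$, the integral in \eqref{marchaud} stays bounded as $t\to0$. We conclude that
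$$|\la g,(R\ot u)f\ra|=|\varphi'(0)|\le C\tau$$
with $C$ depending only on $m$ and $\sigma$.

(ii) Let $X$ be the $\ell_2$-sum of the spaces $Z_d$, $d\ge2$, and let $u_j:X\to X$ act on $Z_d$ as the multiplication by $(4d)^{-1/p_j'}$. By \eqref{example} and Minkowski's inequality, $\ty_{p_j}(u_j)\le1$. However, $K(u_m\cdots u_1)\ge(4d)^{-\sigma}\sqrt{d/2}$ for every $d$.
\end{proof}

We next describe a transference from the cube to a symmetric convolution semigroup $T_tf=\mu_t*f$. It will be needed again in section~5, so we allow several blocks of variables.

Fix times $t_1,\dots,t_m>0$ and an integer $n$. Let $\xi=(\xi_{k,l})_{k\le m,\,l\le n}$ be a family of independent random elements of $G$, where $\xi_{k,l}$ has law $\mu_{2t_k/n}$. Write a point of $(D_n)^m$ as $x=(x_{k,l})$, and define
$$Wf(z,\xi,x)=f\Big(z+\sum_{(k,l):\,x_{k,l}=-1}\xi_{k,l}\Big),\quad z\in G.$$
By the invariance of the Haar measure, $W$ is a positive isometry for every $L_r$-norm. So $W$ and its adjoint $W^*$ extend to contractions between the $X$-valued $L_r$-spaces.

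Let $U_\rho^{[k]}$ denote $U_\rho$ acting on the $k$-th block of $x$. For $|\rho|\le1$ it flips each sign of this block with probability $(1-\rho)/2$, independently. Flipping $x_{k,l}$ changes the argument of $f$ by $\pm\xi_{k,l}$, which has law $\mu_{2t_k/n}$ by symmetry. Hence for $s_1,\dots,s_m\in[0,1]$
$$W^*U_{s_1}^{[1]}\cdots U_{s_m}^{[m]}W=\prod_{k=1}^m\Big(1-\frac{1-s_k}2\,\big(1-T_{2t_k/n}\big)\Big)^n.$$
By the spectral theorem, as $n\to\infty$,
\begin{equation}\label{limit}
W^*U_{s_1}^{[1]}\cdots U_{s_m}^{[m]}W\longrightarrow T_{(1-s_1)t_1+\dots+(1-s_m)t_m}
\end{equation}
strongly on $L_2(G)$, where $T_0={\rm Id}$. All these operators are positive contractions on $L_1(G)$ and $L_\infty(G)$. So the convergence is strong on $L_r(G)$ for $1<r<\infty$, and by density on $L_r(G;X)$.

\begin{proof}[Proof of Theorem~\ref{analytic}]
(i) Integrating the first inequality of Lemma~\ref{derivatives} (iii), we get
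$$\|U_\rho-U_0\|\le K_r(X)\log\frac1{1-\rho}\,,\quad0\le\rho<1.$$
By \eqref{limit} with $m=1$, the same bound holds for $\|T_{(1-\rho)t}-T_t\|$ on $L_r(G;X)$. If $f\in L_r(G)\ot X$, then $t\mapsto T_tf$ is differentiable, since the scalar semigroup is analytic \cite[Chapter~III]{St}. Dividing by $\rho$ and letting $\rho\to0$, we obtain $\|t\,\partial T_tf\|\le K_r(X)\|f\|$. The assertion follows by density.

(ii) Let $\T=\real/2\pi\ent$ and $\beta(a)={\rm sgn}(\cos a)$. The map
$$\iota f(a_1,\dots,a_d)=f\big(\beta(a_1),\dots,\beta(a_d)\big)$$
is an isometry from $L_r(D_d;X)$ into $L_r(\T^d;X)$, and $\iota^*$ is a conditional expectation. Let $H_t$ act on periodic functions. Checking on Walsh functions, we find
\begin{equation}\label{torus}
\iota^*H_t\,\iota=U_{\gamma(t)},\quad\text{where}\quad\gamma(t)=\int_\T\beta\,H_t\beta=\frac8{\pi^2}\sum_{k\ge1\text{ odd}}\frac{e^{-k^2t}}{k^2}\,.
\end{equation}
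The function $\gamma$ decreases from $1$ to $0$ and $\gamma'<0$. Let $t_0$ satisfy $\gamma(t_0)=1/2$. By \eqref{torus} and Lemma~\ref{derivatives} (iii), the norm of $R$ on $L_r(D_d;X)$ is at most
$$\frac3{2t_0|\gamma'(t_0)|}\,\big\|t_0\,\partial H_{t_0}\big\|_{L_r(\T^d;X)\to L_r(\T^d;X)}.$$
The operator $\partial H_{t_0}$ is the convolution by an integrable function on $\real^d$. Applying it to a periodic function truncated to a large cube, and letting the cube grow, we see that its norm on $L_r(\T^d;X)$ is at most its norm on $L_r(\real^d;X)$. This proves (ii).

(iii) Let $\nu$ be the measure defining $S$. We repeat the proof of Theorem~\ref{main} (i) on the product space $(G^n,\nu^{\ot n})$. Let $\E_l$ be the integration in the $l$-th variable, and put
$$\widetilde U_\rho=\prod_{l=1}^n\big(\E_l+\rho(1-\E_l)\big),\qquad Q=\widetilde U_0'.$$
The operator $\widetilde U_\rho$ is a contraction on $L_2(G^n;X)$ for $0\le\rho\le1$. Let $\kappa$ be the norm of $Q$ on this space; it is finite. We claim that $\kappa\le(64\,\ty_p(X))^{p'}$. We may assume $\kappa\ge1$ and $\ty_p(X)<\infty$.

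The identities \eqref{partition} and \eqref{der} are algebraic. They remain valid for $\widetilde U_\rho$ and $Q$, with the range of the projection $\prod_{l\in A}(1-\E_l)\prod_{l\notin A}\E_l$ in the role of $w_A$. The inequality \eqref{fubini} also remains valid. Thus $\|\widetilde U_\rho''\|\le16\kappa^2$ for $0\le\rho\le1/2$, and by Taylor's formula
\begin{equation}\label{hoeff}
\|\widetilde U_\rho-\widetilde U_0\|\ge\rho\kappa-8(\rho\kappa)^2=\frac1{32}\quad\text{for}\quad\rho=\frac1{16\kappa}\,.
\end{equation}

Now take independent points $y^1,\dots,y^N$ of $G^n$ with law $\nu^{\ot n}$. Form $x$ by choosing each coordinate $x_l$ uniformly among $y^1_l,\dots,y^N_l$, independently. Then $x$ has law $\nu^{\ot n}$ and $\E(f(y^i)|x)=\widetilde U_{1/N}f(x)$. By Jensen's inequality and symmetrization,
$$\big\|(\widetilde U_{1/N}-\widetilde U_0)f\big\|_2\le\Big\|\frac1N\sum_{i=1}^N\big(f(y^i)-\E f\big)\Big\|_2\le2b_N(X)\|f\|_2.$$
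Composing with $\widetilde U_{N\rho}$, we get $\|\widetilde U_\rho-\widetilde U_0\|\le2b_N(X)$ for $0\le\rho\le1/N$. Let $N$ be the smallest integer greater than $(64\,\ty_p(X))^{p'}$. Then $2b_N(X)<1/32$, so \eqref{hoeff} forces $16\kappa<N$. The claim follows.

Finally, let $\widetilde Wf(z,y)=f(z+y_1+\dots+y_n)$. Resampling one coordinate of $y$ changes the argument of $f$ by a random element with law $\nu*\nu$. Hence
$$\widetilde W^*\widetilde U_\rho\widetilde W=\big(\rho+(1-\rho)T\big)^n.$$
Differentiating at $\rho=0$ gives $n(T^{n-1}-T^n)=\widetilde W^*Q\widetilde W$, whose norm is at most $\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{g}}

In the proofs of (i) and (ii), all norms are those of $L_q(\Omega;X)$ or of operators on this space. Fix $f\in L_q(\Omega;X)$ and put
$$A=\sup_{t>0}\|t\,\partial T_t\|,\qquad\Gamma=\Big(\int_0^\infty\|t\,\partial T_tf\|^q\,\frac{dt}t\Big)^{1/q}.$$
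By Fubini's theorem, $\Gamma$ is the left hand side of \eqref{LPS} for $r=q$. Since $M<\infty$, both $A$ and $\Gamma$ are finite by \cite{P2,X1}. We use nothing else from these papers. For $0<\e\le1/2$ let
$$\Lambda(\e)=\Big(\int_0^\infty\big\|(T_{(1-\e)t}-T_t)f\big\|^q\,\frac{dt}t\Big)^{1/q}.$$

\begin{lem}\label{absorb}
If $0<\e\le1/2$ and $16\e A\le1$, then $\Gamma\le2\Lambda(\e)/\e$. If moreover $16\e A=1$, then
$$\sup_{t>0}\big\|T_{(1-\e)t}-T_t\big\|\ge\frac1{32}\,.$$
\end{lem}

\begin{proof}
For $s\ge t/2$ we have $\partial^2T_s=T_{s-t/2}(\partial T_{t/4})^2$. So Taylor's formula gives, for every $g\in L_q(\Omega;X)$,
$$\e\|t\,\partial T_tg\|\le\big\|(T_{(1-\e)t}-T_t)g\big\|+8\e^2A\,\big\|\tfrac t4\,\partial T_{t/4}\,g\big\|.$$
Take $g=f$ and the norm in $L_q(dt/t)$. This gives $\e\Gamma\le\Lambda(\e)+\e\Gamma/2$, which is the first assertion. Taking instead the supremum over $t$ and $\|g\|\le1$, we get $\e A/2\le\sup_t\|T_{(1-\e)t}-T_t\|$, which is the second.
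\end{proof}

\begin{proof}[Proof of Theorem~\ref{g} {\rm(i)}]
We start as Hyt\"onen and Naor do in \cite[Lemma~24]{HN}. Let $h>0$. By Rota's theorem \cite[Chapter~IV]{St}, the sequence $(T_{kh}f)_{k\ge0}$ is the image under one conditional expectation of a reversed martingale whose $L_q$-norms are at most $\|f\|$. Hence
\begin{equation}\label{rota}
\sum_k\big\|(T_{s_k}-T_{s_{k-1}})f\big\|^q\le M^q\|f\|^q
\end{equation}
for every finite increasing sequence $(s_k)$ of nonnegative multiples of $h$. By continuity, \eqref{rota} holds for every increasing sequence in $[0,\infty)$. Take $s_k=(1-\e)^{-k}t$, $k\in\ent$, and integrate over $1\le t\le(1-\e)^{-1}$ against $dt/t$. We obtain
\begin{equation}\label{L1}
\Lambda(\e)\le(2\e)^{1/q}M\|f\|.
\end{equation}

Next take $s_k=k\e t$ for $0\le k\le\lfloor1/\e\rfloor$. By contractivity, each term in \eqref{rota} is then at least $\|(T_{(1-\e)t}-T_t)f\|^q$. There are at least $1/(2\e)$ terms and $f$ is arbitrary, so
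$$\sup_{t>0}\big\|T_{(1-\e)t}-T_t\big\|\le(2\e)^{1/q}M.$$
If $A\ge1/8$, we apply this with $\e=1/(16A)$, and Lemma~\ref{absorb} gives $A\le(32M)^q/8$. This bound is trivial if $A<1/8$, because $M\ge1$.

We can thus use the first part of Lemma~\ref{absorb} with $\e=\frac12(32M)^{-q}$. By \eqref{L1}, $\Lambda(\e)\le\|f\|/32$, whence $\Gamma\le(32M)^q\|f\|$.
\end{proof}

For convolution semigroups the majority vote improves the factor $\e^{1/q}$ in \eqref{L1} to $\e^{2/q}$.

\begin{lem}\label{square}
Let $\{T_t\}_{t>0}$ be a symmetric convolution semigroup and let $N$ be odd. Then
$$\Lambda(\rho_N/2)\le N^{-1/q}M\|f\|.$$
\end{lem}

\begin{proof}
We first show that every $F:(D_n)^m\to X$ satisfies
\begin{equation}\label{cube}
N\sum_{k=1}^m\big\|U_0^{[1]}\cdots U_0^{[k-1]}\big(U_{\rho_N}^{[k]}-U_0^{[k]}\big)F\big\|_q^q\le M^q\|F\|_q^q.
\end{equation}
Let $y_k^i$, $1\le k\le m$, $1\le i\le N$, be independent uniform points of $D_n$, and let $x_k$ be the coordinatewise majority of $y_k^1,\dots,y_k^N$. Reveal these points in the order
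$$y_m^1,\dots,y_m^N,\ y_{m-1}^1,\dots,y_{m-1}^N,\ \dots,\ y_1^1,\dots,y_1^N.$$
Let $d_k^i$ be the martingale difference of the random variable $\Phi=F(x_1,\dots,x_m)$ at the step where $y_k^i$ is revealed. The past of this step determines $x_{k+1},\dots,x_m$ and is independent of $y_k^i$. Therefore
$$\E\big(d_k^i\,|\,y_k^i,x_{k+1},\dots,x_m\big)=\E\big(\Phi\,|\,y_k^i,x_{k+1},\dots,x_m\big)-\E\big(\Phi\,|\,x_{k+1},\dots,x_m\big).$$
By \eqref{maj}, the right hand side is the function inside the $k$-th norm in \eqref{cube}, evaluated at the uniform point $(y_k^i,x_{k+1},\dots,x_m)$. So that norm is at most $\|d_k^i\|_q$ for each $i$. Summing $q$-th powers over $i$ and $k$ and using the martingale cotype of $X$, we get \eqref{cube}.

Now let $t>0$, and let $W$ be the map of section~4 associated with the times $t_k=2^kt$. Apply \eqref{cube} to $F=Wf(z,\xi,\cdot)$ and integrate in $(z,\xi)$. Then apply the contraction $W^*$ to each term and let $n\to\infty$. Since $t_1+\dots+t_{k-1}=t_k-2t$, \eqref{limit} yields
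$$N\sum_{k=1}^m\big\|\big(T_{(2-\rho_N)t_k-2t}-T_{2t_k-2t}\big)f\big\|^q\le M^q\|f\|^q.$$
Apply the contraction $T_{2t}$ to each term. As $t$ and $m$ are arbitrary, we deduce, with $\e=\rho_N/2$, that
$$N\sum_{k\in\ent}\big\|\big(T_{(1-\e)2^kt}-T_{2^kt}\big)f\big\|^q\le M^q\|f\|^q,\quad\forall\,t>0.$$
It remains to integrate over $1\le t\le2$ against $dt/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{g} {\rm(ii)}]
We first estimate $A$. For $F:D_n\to X$, the norm of $\widehat F(\{l\})$ is at most the $L_q$-norm of the $l$-th dyadic martingale difference of $F$. So $\sum_l\|\widehat F(\{l\})\|^q\le M^q\|F\|_q^q$, and by duality
$$\Big\|\sum_l\e_lx_l^*\Big\|_{L_{q'}(X^*)}\le M\Big(\sum_l\|x_l^*\|^{q'}\Big)^{1/q'},\quad\forall\,x_l^*\in X^*.$$
We use Kahane's inequalities for Rademacher sums in the forms $\|\cdot\|_2\le\sqrt2\,\|\cdot\|_1$ and $\|\cdot\|_q\le\sqrt{q-1}\,\|\cdot\|_2$ (see \cite[Chapter~6]{HNVW}). The first gives $\ty_{q'}(X^*)\le\sqrt2M$, and the second gives $K_q(X)\le\sqrt q\,K(X)=\sqrt q\,K(X^*)$. Hence by Theorem~\ref{analytic} (i) and Theorem~\ref{main} (i),
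$$A\le\sqrt q\,\big(16\sqrt2M\big)^{q/2}\le B,\quad\text{where}\quad B=(50M)^{q/2}.$$

Choose an odd $N$ with $64B^2\le N\le65B^2$, and put $\e=\rho_N/2$. By \eqref{rhoN}, $16\e A\le1$ and $1/\e\le2\sqrt{130}\,B$. By Lemma~\ref{square},
$$\Lambda(\e)\le B^{-2/q}M\|f\|=\|f\|/50.$$
Lemma~\ref{absorb} then gives $\Gamma\le\frac{4\sqrt{130}}{50}\,B\|f\|\le B\|f\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{g} {\rm(iii)}]
The space $Y=L_1(D_d)$ is $2$-isomorphic to $L_s(D_d)$ for $s=d/(d-1)$. The $2$-uniform convexity of $L_s$ gives $M_2(L_s)\les(s-1)^{-1/2}$ (see \cite{BCL,P1}), so $M_2(Y)\les\sqrt d$. The map sending a function to its sequence of martingale differences has norm at most $2$ from $L_\infty(Y)$ to $\ell_\infty(L_\infty(Y))$. By interpolation, $M_q(Y)\les d^{1/q}$.

Let $f_0$ be the function \eqref{riesz} and $a=d^{-1/2}$. For every $x\in D_d$,
$$\E_y\Big(U_\rho f_0(x)(y)\;e^{{\rm i}a\sum_lx_ly_l}\Big)=(\cos a+{\rm i}\rho\sin a)^d.$$
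Differentiating in $\rho$, we find
$$\|U_\rho'f_0(x)\|_Y\ge d\,\sin a\,(\cos a)^{d-1}\ge\frac{\sqrt d}4\,,\quad\forall\,x\in D_d,\ \rho\in\real.$$
Let $f=\iota f_0$. This is a periodic function with $\|f\|_Y=1$ almost everywhere. By \eqref{torus},
$$\|t\,\partial H_tf\|_{L_1(\T^d;Y)}\ge t\,|\gamma'(t)|\,\frac{\sqrt d}4\,.$$
Integrating over $1\le t\le2$ and using H\"older's inequality, we get
$$\sqrt d\les\left\|\Big(\int_1^2\|t\,\partial H_tf\|_Y^q\,\frac{dt}t\Big)^{1/q}\right\|_{L_r(\T^d)}.$$
Finally apply \eqref{LPS} to $f$ truncated to a large cube of $\real^d$, and let the cube grow. The kernels of $\partial H_t$, $1\le t\le2$, have a common integrable majorant. So in the limit we find that the right hand side above is at most $L$.
\end{proof}

\section{Open problems}

The power of $\ty_p(X)$ in Theorem~\ref{main} is exact, but the factor $16^{p'/2}$ is probably far too large when $p$ is close to $1$.

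\begin{pb}
Does one have $K(X)\les p'\,\ty_p(X)^{p'/2}$? Can one take $C_\delta\les1/\delta$ in Lemma~\ref{delta}?
\end{pb}

Theorem~\ref{operators} does not cover the critical case. For $m=1$ and $p_1=2$ the conclusion does hold, as one sees by letting $\rho\to0$ in Lemma~\ref{upper}.

\begin{pb}
Is Theorem~\ref{operators} {\rm(i)} true when $\sigma=1/2$ and $m\ge2$?
\end{pb}

The exponents in Theorem~\ref{analytic} (iii) and Theorem~\ref{g} (i) are twice as large as those obtained for convolution semigroups. In these two situations we have no substitute for the majority vote.

\begin{pb}
Determine the best exponent of $\ty_p(X)$ in Theorem~\ref{analytic} {\rm(iii)}, and the best exponent of $M_q(X)$ in Theorem~\ref{g} {\rm(i)}. The latter lies between $q/2$ and $q$.
\end{pb}

\end{document}
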